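# Large Beltrami waves prevent blow-up in the Navier–Stokes and MHD equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth periodic velocity field generates a global smooth solution of the three-dimensional Navier–Stokes equations once a sufficiently strong Beltrami wave of longer wavelength is added to it. Quantitatively, the wave of unit amplitude is stable under perturbations of size $\nu^{11/12}$, which is much larger than the viscosity $\nu$. We also obtain global smooth solutions of the MHD system from arbitrary data plus a strong field, both on the torus and with finite energy in $\mathbb R^3$.

## 1. Introduction

The motion of an incompressible conducting fluid is governed by the MHD system

$$u_t+u\cdot\nabla u-h\cdot\nabla h+\nabla P=\nu\Delta u+f,\tag{1.1}$$

$$h_t+u\cdot\nabla h-h\cdot\nabla u=\mu\Delta h,\tag{1.2}$$

$$\nabla\cdot u=\nabla\cdot h=0,\qquad (u,h)|_{t=0}=(u_0,h_0).\tag{1.3}$$

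Here $u$ is the velocity, $h$ the magnetic field, $P$ the pressure, $f$ a given force, and $\nu,\mu>0$. All initial data below are smooth and divergence free.

For $h\equiv0$ these are the Navier–Stokes equations. Data that are small compared with $\nu$ in a critical norm give global smooth solutions [11, 14], and the same holds for MHD (see [23]). For large data one must allow for singularities. A blow-up driven by a smooth force is constructed in [21], and an unforced one has been announced in [1]. We use neither work, but they make it natural to ask what can prevent a singularity.

Beltrami fields, the eigenfields of the curl, are a classical source of large global solutions. Lei, Lin and Zhou [15] proved global regularity for the Navier–Stokes equations with large, nearly Beltrami data. Lin, Zhang and Zhou [17] treated MHD data

$$u_0=u_{01}+\alpha_1v_0,\qquad h_0=h_{01}+\alpha_2v_0,\tag{1.4}$$

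with $v_0$ large and nearly Beltrami; see [22] for the torus. In these results the free part $(u_{01},h_{01})$ must be small. In [17] its admissible size even decreases exponentially as $v_0$ grows.

Our purpose is to remove this smallness altogether. For suitable Beltrami fields, we show that the admissible size of the free part *tends to infinity* with the amplitude.

Let

$$\mathbb T=(\mathbb R/L_1\mathbb Z)\times(\mathbb R/L_2\mathbb Z)\times(\mathbb R/2\pi\mathbb Z),\qquad L_1,L_2<2\pi,$$

and

$$v=(\sin x_3,\cos x_3,0),\qquad\text{so that}\quad \nabla\times v=v .$$

**Theorem 1.1.** *Let $h\equiv0$. There are constants $c,C>0$, depending only on $L_1,L_2$, with the following property. Let $A>0$, and let $u_{01}$ and $f$ be smooth with zero mean on $\mathbb T$. Suppose that*

$$\|u_{01}\|_{H^4}\le c\,\nu\Big(1+\frac A\nu\Big)^{1/12},\qquad \|f(t)\|_{H^3}\le c\,\nu^2\Big(1+\frac{Ae^{-\nu t}}\nu\Big)^{1/12}\quad(t\ge0).\tag{1.5}$$

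*Then the Navier–Stokes equations with $u_0=u_{01}+Av$ have a global smooth solution. If $f=0$, it satisfies*

$$\|u(t)-Ae^{-\nu t}v\|_{L^2}\le Ce^{-\nu t/2}\|u_{01}\|_{H^4}.\tag{1.6}$$

The condition on the periods does not restrict the data, because the third period may be replaced by a multiple of itself. In the standard periodic setting we obtain the following.

**Corollary 1.2.** *Let $\nu>0$. Let $u_{01}$ be any $\mathbb Z^3$-periodic datum, and let $f$ be any smooth $\mathbb Z^3$-periodic force with $\|f(t)\|_{H^3}\to0$ as $t\to\infty$. For every sufficiently large $A$, the Navier–Stokes equations with force $f$ and initial velocity*

$$u_{01}+A(\sin\pi x_3,\cos\pi x_3,0)$$

*have a global smooth solution, with periods $(1,1,2)$.*

A Beltrami magnetic field has the same effect on the full system.

**Theorem 1.3.** *Let $f=0$ and $|m|<1$, and assume that $m=0$ or $\nu=\mu$. For every $E>0$ there is $A_0$ with the following property. If $A\ge A_0$, and $u_{01},h_{01}$ have zero mean on $\mathbb T$ with $\|(u_{01},h_{01})\|_{H^2}\le E$, then (1.1)–(1.3) with*

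$$u_0=u_{01}+mAv,\qquad h_0=h_{01}+Av$$

*has a global smooth solution.*

The last statement is simpler. It concerns the finite-energy setting of [17], and its profile $v_0$ may be taken nearly Beltrami.

**Theorem 1.4.** *Let $f=0$ and $\nu=\mu$. Let $u_{01},h_{01},v_0\in H^\infty(\mathbb R^3)$ be divergence free, with $v_0(0)\ne0$. If $A$ is sufficiently large, and $R$ is sufficiently large depending on $A$, then (1.1)–(1.3) on $\mathbb R^3$ with*

$$u_0=u_{01}+Av_0(x/R),\qquad h_0=h_{01}+Av_0(x/R)$$

*has a global smooth solution.*

*Remark.* With $A=1$, Theorem 1.1 gives stability under perturbations of size $\nu^\gamma$, where $\gamma=11/12$. For comparison, the known exponent is $1$ for Couette flow [4, 26] and $7/4$ for Kolmogorov flow [16]. For the flow $v$ itself, maintained by a force, the exponent known to us is $7/4$ [24]. Only an exponent $\gamma<1$ yields a statement about arbitrary data. To our knowledge, such exponents were previously obtained for three-dimensional shear flows only with an additional mechanism, such as stratification [8].

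*Remark.* Blow-up is known to be suppressed by a fast Coriolis force [2], by transport noise with high probability [10], and in scalar models by prescribed mixing flows [13], including the flow $v$ [9]. In Theorem 1.1 the equations are unchanged. The wave is part of the solution, and it stretches the vorticity of the perturbation as well as transporting it.

*Remark.* The proof uses three facts.

1. The direction of $v$ turns with height, so every horizontal Fourier mode is sheared. The streaks that a unidirectional flow amplifies by a factor $A$ do not occur.
2. Since $v$ is Beltrami, a change of unknown removes the linear vortex stretching.
3. A positive commutator gives enough damping of the vertical velocity to control the nonlinearity.

The conserved norm in Lemma 2.1 is standard for Kolmogorov flow [18, 27]. Our commutator is a bounded version of the hypocoercive cross term in [25], and (2.7) is a form of the vorticity depletion of [6, 27]. Theorem 1.3 combines Woltjer's energy–helicity functional [28] with the absence of $H^1$ eigenfunctions, as in [7]. Theorem 1.4 uses the separation of Alfvén waves [3] and then the smallness of one Elsässer variable, as in [12].

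Several questions are left open. We do not claim that $11/12$ is optimal. The proof does not cover $\max(L_1,L_2)=2\pi$, and for longer horizontal periods a strong wave is linearly unstable [19]. We also do not settle the case $\mu=0$ raised in [17].

## 2. Proof of the main results

We use the standard local theory [5, 20, 23]: a smooth solution exists for a short time, and it continues as long as its $H^1$ norm stays bounded.

The subscript $h$ denotes the first two components or variables. We write $\bar w$ for the average of $w$ in $(x_1,x_2)$, and $w_\ne=w-\bar w$. Every nonzero horizontal frequency satisfies

$$|k|\ge k_0:=2\pi/\max(L_1,L_2)>1.$$

Set

$$[w]=\|w\|_{L^2_{x_3}H^2_{x_h}},\qquad \|w\|_{p,q}=\|w\|_{L^p(0,T;L^q_{x_3}H^2_{x_h})}.$$

Since $H^2_{x_h}$ is an algebra, Hölder's inequality holds for these norms up to a constant. For functions with zero horizontal average,

$$\|w\|_{2,\infty}^2\lesssim\|w\|_{2,2}\|\nabla w\|_{2,2}.\tag{2.1}$$

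Implicit constants never depend on $A$, $k$ or $T$.

We begin with the Navier–Stokes equations. The substitution $u(t,x)=\nu\tilde u(\nu t,x)$ reduces the problem to $\nu=1$. Put $\bar A=1+A$ and $u=Ae^{-t}v+w$. Then $w$ is divergence free, has zero mean, and solves

$$w_t-\Delta w+Ae^{-t}(v\cdot\nabla w+w_3v')+\nabla P=-N,\tag{2.2}$$

where $N=w\cdot\nabla w-f$. In particular $\bar w_3=0$.

Let $q=\Delta w_3$ and $\omega=\partial_1w_2-\partial_2w_1$. Since $v''=-v$ and $v'=(v_2,-v_1,0)$, eliminating the pressure gives

$$\begin{aligned}q_t-\Delta q+Ae^{-t}v\cdot\nabla(q+w_3)&=F_q:=-\Delta N_3+\partial_3\nabla\cdot N,\\ \omega_t-\Delta\omega+Ae^{-t}v\cdot\nabla(\omega-w_3)&=F_\omega:=\partial_2N_1-\partial_1N_2.\end{aligned}\tag{2.3}$$

The terms containing $w_3$ cancel in the sum. Thus $p=q+\omega$ solves a forced advection–diffusion equation.

On the mode $k\ne0$ we have $v\cdot\nabla=i|k|\cos z$, where $z$ is a translate of $x_3$. Hence $p$ and $q$ both solve

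$$\phi_t-\Delta_k\phi+iA|k|e^{-t}\cos z\;\mathcal P\phi=F,\qquad \Delta_k=\partial_z^2-|k|^2,\quad \mathcal P=1+\sigma\Delta_k^{-1},\tag{2.4}$$

with $\sigma=0$ for $p$ and $\sigma=1$ for $q$. For $\phi=\sum\phi_ne^{inz}$ write

$$\rho_n=(|k|^2+n^2)^{1/2},\qquad \|\phi\|_s^2=\sum_n\rho_n^{2s}|\phi_n|^2 .$$

The symbol of $\mathcal P$ is $\mathcal P_n=1-\sigma\rho_n^{-2}\in[1-k_0^{-2},1]$.

**Lemma 2.1.** *Let $\phi$ be a smooth solution of (2.4) on $[0,T]$. Put $\beta=\bar A|k|$ and $I^2=\|\phi(0)\|_0^2+\int_0^Te^t\|F\|_{-1}^2\,dt$. Then*

$$\sup_{t\le T}e^t\|\phi\|_0^2+\int_0^Te^t\|\phi\|_1^2\,dt\lesssim I^2,\tag{2.5}$$

$$\int_0^T\|\sin z\;\mathcal P\phi\|_0^2\,dt\lesssim\beta^{-2/3}I^2,\qquad\int_0^T\|\phi\|_0^2\,dt\lesssim\beta^{-1/3}I^2.\tag{2.6}$$

*If $\sigma=1$, then also*

$$\int_0^T\|\phi\|_{-3/2}^2\,dt\lesssim\beta^{-1}I^2.\tag{2.7}$$

*Proof.* Set $y_n=e^{t/2}\mathcal P_n^{1/2}\phi_n$, $G_n=e^{t/2}\mathcal P_n^{1/2}F_n$ and $a_n=\frac12(\mathcal P_n\mathcal P_{n+1})^{1/2}$. Then

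$$\dot y_n+(\rho_n^2-\tfrac12)y_n+iA|k|e^{-t}(a_ny_{n+1}+a_{n-1}y_{n-1})=G_n .$$

The last term on the left is skew-adjoint on $\ell^2$, so the energy estimate gives (2.5). If $A\le1$, the other bounds follow from (2.5) and $\|\phi\|_0\le|k|^{-1}\|\phi\|_1$. Assume therefore that $A\ge1$, so that $A|k|\simeq\beta$.

For $M\ge1$ define

$$g(x)=\frac{x}{\sqrt{1+x^2}},\qquad g_n=g\Big(\frac{n+1/2}{M}\Big),\qquad\gamma_n=g_n-g_{n-1}>0,$$

and consider

$$\mathcal G=-\sum_ng_na_n\operatorname{Im}(\overline{y_n}\,y_{n+1}).$$

Since $|g_n|\le1$, we have $|\mathcal G|\le\|y\|_0^2$. The diagonal term and the force contribute $O(\|y\|_1^2+\|G\|_{-1}^2)$ to $\dot{\mathcal G}$, uniformly in $M$. The skew term contributes $A|k|e^{-t}\mathcal Q(y)$, where summation by parts gives

$$\mathcal Q(y)=\sum_n(g_na_n^2-g_{n-1}a_{n-1}^2)|y_n|^2-\sum_n\gamma_na_na_{n-1}\operatorname{Re}(\overline{y_{n-1}}\,y_{n+1}).$$

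Completing the square, we find

$$\mathcal Q(y)=\frac12\sum_n\gamma_n|a_ny_{n+1}-a_{n-1}y_{n-1}|^2+\sum_nd_n|y_n|^2,$$

with

$$d_n=(a_n^2-a_{n-1}^2)\Big(\frac{g_n+g_{n-1}}2+\frac{\gamma_{n-1}-\gamma_{n+1}}4\Big)-\frac{a_n^2+a_{n-1}^2}4\,(\gamma_{n+1}-2\gamma_n+\gamma_{n-1}).\tag{2.8}$$

Moreover,

$$|a_ny_{n+1}-a_{n-1}y_{n-1}|^2=e^t\,\mathcal P_n|(\sin z\;\mathcal P\phi)_n|^2 .$$

Integrating $\dot{\mathcal G}$ in time and using (2.5), we obtain

$$\int_0^T\sum_n\mathcal P_n\Big(\frac{\gamma_n}2|(\sin z\;\mathcal P\phi)_n|^2+d_n|\phi_n|^2\Big)dt\le C\beta^{-1}I^2,\tag{2.9}$$

with $C$ independent of $M$.

A direct computation gives

$$a_n^2-a_{n-1}^2=\frac{\sigma\,\mathcal P_n\,n}{\rho_{n-1}^2\rho_{n+1}^2}.\tag{2.10}$$

The function $g$ is odd and increasing, and $\gamma_n$ is even and decreasing in $|n|$. Hence $g_n+g_{n-1}$ and $\gamma_{n-1}-\gamma_{n+1}$ both have the sign of $n$. The first term in (2.8) is therefore nonnegative, and $d_n\ge-CM^{-3}$.

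To prove (2.6), choose $M=\beta^{1/3}$. For $|n|\le M$ we have $\gamma_n\gtrsim M^{-1}$ and use (2.9). For $|n|>M$ we use (2.5). Together these give

$$\int_0^T\|\sin z\;\mathcal P\phi\|_0^2\,dt\lesssim(M\beta^{-1}+M^{-2})I^2\lesssim\beta^{-2/3}I^2.$$

Integrating $(\sin z\cos z\,|\psi|^2)'$ over a period shows that $\|\psi\|_0^2\lesssim\|\sin z\;\psi\|_0\|\psi\|_1$. Taking $\psi=\mathcal P\phi$ gives the second bound in (2.6).

To prove (2.7), let $\sigma=1$ and choose $M=K|k|$, where $K$ is a large fixed constant. By (2.9), it suffices to show that $d_n\gtrsim\rho_n^{-3}$. With $x=n/M$,

$$\gamma_{n+1}-2\gamma_n+\gamma_{n-1}=M^{-3}\Big(g'''(x)+O\big(M^{-1}(1+x^2)^{-3}\big)\Big),\qquad g'''(x)=\frac{3(4x^2-1)}{(1+x^2)^{7/2}}.$$

If $|x|\le2/5$, then $g'''(x)$ is negative and bounded away from zero. Hence $d_n\gtrsim M^{-3}\ge K^{-3}\rho_n^{-3}$.

If $|x|\ge2/5$, then $|n|\ge\frac25K|k|$, so (2.10) equals $n^{-3}(1+O(K^{-1}))$. Since $a_n^2+a_{n-1}^2\le\frac12$, formula (2.8) yields

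$$|n|^3d_n\ge|g(x)|\Big(1-\frac32\,\frac{x^4}{(1+x^2)^3}\Big)-O(K^{-1})\ge\frac79\,g(2/5)-O(K^{-1}).$$

Here we used $x^4/(1+x^2)^3\le4/27$. The right side is positive for large $K$, which proves (2.7). $\square$

We next prove a linear stability result for (2.2), uniform in $A$. Define

$$\Phi=(\nabla_hw_h,\nabla^2w_3),\qquad D_A(w)=[\Phi]+[\partial_3\bar w]+\bar A^{-1/3}[\nabla w_\ne].$$

The field $\Phi$ has zero horizontal average. For divergence-free $w$ with zero mean,

$$\|w\|_{L^2}+\bar A^{-1/3}\|w\|_{H^1}\lesssim D_A(w)\lesssim\|w\|_{H^4}.\tag{2.11}$$

**Theorem 2.2.** *Let $w$ be a smooth, divergence-free, mean-zero solution of (2.2) on $[0,T]$, with any smooth mean-zero $N$. Put*

$$X=D_A(w(0))+\big\|e^{t/2}(N_h,\nabla N_3,\nabla\cdot N)\big\|_{2,2}.$$

*Then*

$$\sup_{t\le T}e^{t/2}D_A(w(t))+\big\|e^{t/2}(\nabla\Phi,\partial_3^2\bar w)\big\|_{2,2}\le C_1X,\tag{2.12}$$

$$\|\Phi\|_{2,2}\lesssim\bar A^{-1/6}X,\qquad\|\nabla_hw_3\|_{4,\infty}\lesssim\bar A^{-1/4}X.\tag{2.13}$$

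*Proof.* The horizontal average solves $\partial_t\bar w_h-\partial_3^2\bar w_h=-\bar N_h$. Its part of (2.12) is the $H^1$ energy estimate, together with the Poincaré inequality on $\mathbb R/2\pi\mathbb Z$, whose constant is $1$.

By Minkowski's inequality, it remains to prove the bounds for a single mode $k\ne0$. Let $X_k$ be the quantity $X$ for this mode, without the weight coming from $H^2_{x_h}$. By (2.3),

$$\|F_q\|_{-1}+\|F_\omega\|_{-1}+|k|^{-1}\|F_\omega\|_0\lesssim\|(N_h,\nabla N_3,\nabla\cdot N)\|_0 .$$

Thus Lemma 2.1 applies to $q$ and to $p$, with $I\lesssim X_k$.

The horizontal curl of $w_h$ is $\omega=p-q$, and its horizontal divergence is $-\partial_3w_3$. Consequently

$$\|\Phi\|_s\lesssim\|p\|_s+\|q\|_s\quad(s=0,1),\qquad\|\nabla w\|_0\lesssim\|\Phi\|_0+|k|^{-1}\|\partial_z\omega\|_0.\tag{2.14}$$

All the asserted bounds on $\Phi$ now follow from (2.5) and (2.6).

For the vertical velocity, we have

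$$\|w_3\|_0\le|k|^{-1/2}\|q\|_{-3/2},\qquad \|w_3\|_1\le|k|^{-1}\|q\|_0,\qquad \|w_3\|_{L^\infty_z}^2\lesssim\|w_3\|_0\|w_3\|_1 .$$

Hence, by (2.5) and (2.7),

$$\int_0^T|k|^4\|w_3\|_{L_z^\infty}^4\,dt\lesssim|k|\int_0^T\|q\|_{-3/2}^2\|q\|_0^2\,dt\lesssim\bar A^{-1}X_k^4 .$$

This completes the proof of (2.13).

Finally, differentiate the equation for $\omega$ in $z$. The energy estimate gives

$$\frac d{dt}\big(e^t\|\partial_z\omega\|_0^2\big)\lesssim\beta\big(\|\sin z\;\omega\|_0+\|w_3\|_1\big)\|\partial_z\omega\|_0+e^t\|F_\omega\|_0^2 .$$

We have $\omega=p-\mathcal Pq+w_3$, with $\sigma=1$, and $\|w_3\|_1\le\|q\|_{-3/2}^{4/5}\|q\|_1^{1/5}$. By Lemma 2.1, the bracket on the right is therefore $O(\beta^{-1/3}X_k)$ in $L^2(0,T)$, while $\|\partial_z\omega\|_0$ is $O(X_k)$ in $L^2(0,T)$. Initially $\|\partial_z\omega\|_0\lesssim|k|\bar A^{1/3}X_k$. Thus

$$e^t\|\partial_z\omega\|_0^2\lesssim\big(|k|^2\bar A^{2/3}+\beta^{2/3}+|k|^2\big)X_k^2\lesssim|k|^2\bar A^{2/3}X_k^2 .$$

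Together with (2.14), this proves (2.12). $\square$

*Proof of Theorem 1.1.* Apply Theorem 2.2 to the local solution, with $N=w\cdot\nabla w-f$. Let

$$\Psi=(w_\ne,\nabla_hw,\nabla w_3,\nabla^2w_3).$$

On each Fourier mode, $\Psi$ is bounded by a constant times $\Phi$. The nonlinear terms occurring in $X$ are

$$(w\cdot\nabla w)_h=w_h\cdot\nabla_hw_h+w_3\partial_3w_h,$$

$$\nabla(w\cdot\nabla w_3)=(w\cdot\nabla)\nabla w_3+\sum_j\nabla w_j\,\partial_jw_3,\qquad\nabla\cdot(w\cdot\nabla w)=\sum_{i,j}\partial_iw_j\,\partial_jw_i .$$

The large derivative $\partial_3w_h$ is always multiplied by $w_3$ or by $\nabla_hw_3$. Every product thus has one of the forms

$$\Psi\Psi,\qquad \bar w\,\Psi,\qquad \partial_3w_h\,(w_3,\nabla_hw_3).$$

By (2.1), (2.12) and (2.13),

$$\|e^{t/2}\Psi\Psi\|_{2,2}\lesssim\|e^{t/2}\Psi\|_{\infty,2}\|\Psi\|_{2,\infty}\lesssim\bar A^{-1/12}X^2,$$

$$\|e^{t/2}\bar w\Psi\|_{2,2}\lesssim\|e^{t/2}\bar w\|_{\infty,\infty}\|\Psi\|_{2,2}\lesssim\bar A^{-1/6}X^2 .$$

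By (2.12), $e^{t/2}\partial_3w_h$ is $O(\bar A^{1/3}X)$ in the norm $\|\cdot\|_{\infty,2}$ and $O(X)$ in the norm $\|\cdot\|_{2,2}$. Since $\bar w_3=0$, the third form is bounded by

$$\|e^{t/2}\partial_3w_h\|_{4,2}\|\nabla_hw_3\|_{4,\infty}\lesssim\bar A^{1/6-1/4}X^2=\bar A^{-1/12}X^2 .$$

We conclude that $X=X(T)$ satisfies

$$X\le D_A(w(0))+C_2\|e^{t/2}f\|_{L^2(0,T;H^3)}+C_2\bar A^{-1/12}X^2.\tag{2.15}$$

The function $X(T)$ is continuous, and $X(0)=D_A(w(0))$.

Suppose first that $f=0$. If $c$ is small, (1.5) and (2.15) give $X\le2D_A(w(0))$ throughout the interval of existence. By (2.11) and (2.12), the $H^1$ norm stays bounded. The solution is therefore global, and (1.6) holds.

For general $f$, fix $\varepsilon$ and $T_0$ such that $9C_2\varepsilon<1$ and $3C_1e^{-T_0/12}\le1$. If $c$ is small, then (1.5) gives

$$D_A(w(0))\le\varepsilon\bar A^{1/12},\qquad C_2\|e^{t/2}f\|_{L^2(0,T_0;H^3)}\le\varepsilon\bar A^{1/12}.\tag{2.16}$$

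By (2.15) and continuity, the solution exists on $[0,T_0]$, with $X\le3\varepsilon\bar A^{1/12}$.

At time $T_0$ the wave has amplitude $A_1=Ae^{-T_0}$, and $\bar A\le e^{T_0}\bar A_1$. Hence

$$D_{A_1}(w(T_0))\le e^{T_0/3}D_A(w(T_0))\le3C_1e^{-T_0/6}\varepsilon\bar A^{1/12}\le\varepsilon\bar A_1^{1/12}.$$

The shifted force $f(T_0+\cdot)$ satisfies the second bound in (1.5) with $A_1$ in place of $A$. So (2.16) holds again at time $T_0$, with amplitude $A_1$. Induction gives a global smooth solution. $\square$

*Proof of Corollary 1.2.* The mean velocity $Y'(t)$ is determined by the means of $u_{01}$ and $f$. Take $Y(0)=0$ and replace $u(t,x)$ by $u(t,x+Y(t))-Y'(t)$. This removes both means and does not increase any Sobolev norm of the data.

Regard the data as having periods $(1,1,2)$. After rescaling by the factor $\pi$, we are on $\mathbb T$ with $L_1=L_2=\pi$. Choose $t_1$ such that $\|f(t)\|_{H^3}\le c\nu^2$ for $t\ge t_1$. Since $\|f(t)\|_{H^3}$ is bounded on $[0,t_1]$, condition (1.5) holds for all large $A$. $\square$

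We turn to the MHD system on $\mathbb T$. Under the assumptions of Theorem 1.3, put

$$b=h-Ae^{-\mu t}v,\qquad r=u-mh,\qquad Z=(r,b).$$

Let $\mathbb P$ be the Leray projection. Then

$$Z_t=Ae^{-\mu t}\mathcal LZ+(\nu\Delta r,\mu\Delta b)+\mathbb P\nabla\cdot G,\tag{2.17}$$

where $G$ is a quadratic expression in $Z$ with constant coefficients, and

$$\mathcal LZ=\Big(\mathbb P\big[(1-m^2)(v\cdot\nabla b+b\cdot\nabla v)-2m\,v\cdot\nabla r\big],\ \ v\cdot\nabla r-r\cdot\nabla v\Big).$$

The operator $\mathcal L$ preserves horizontal frequencies. Since $\bar r_3=\bar b_3=0$, we have $\mathcal L\bar Z=0$. For the same reason, products of two factors $\bar Z$ may be omitted from $G$.

We shall use the identities

$$v\cdot\nabla b+b\cdot\nabla v=(\nabla\times b-b)\times v+\nabla(v\cdot b),\qquad v\cdot\nabla r-r\cdot\nabla v=\nabla\times(r\times v).\tag{2.18}$$

They show that $\mathcal L$ is skew-symmetric with respect to

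$$\mathcal E(Z)=\|r\|_{L^2}^2+(1-m^2)\big(\|b\|_{L^2}^2-\langle\operatorname{curl}^{-1}b,b\rangle\big).$$

Because $k_0>1$, the form $\mathcal E(Z)$ is equivalent to $\|Z\|_{L^2}^2$ when $\bar Z=0$.

**Lemma 2.3.** *For every $\eta>0$ there is $C_\eta$ such that*

$$\|Z\|_{L^2}\le\eta\|\nabla Z\|_{L^2}+C_\eta\|(\mathcal L-i\lambda)Z\|_{H^{-1}}$$

*for all $\lambda\in\mathbb R$ and all pairs $Z\in H^1$ of divergence-free fields with $\bar Z=0$.*

*Proof.* Suppose not. Then there are $Z_j$ and $\lambda_j$ with

$$\|Z_j\|_{L^2}=1,\qquad \|\nabla Z_j\|_{L^2}\le\eta^{-1},\qquad (\mathcal L-i\lambda_j)Z_j\to0\ \text{ in }H^{-1}.$$

The norms $\|Z_j\|_{H^{-1}}$ are bounded below, and $\mathcal LZ_j$ is bounded in $H^{-1}$. Hence $\lambda_j$ is bounded. By compactness we obtain a nonzero $Z\in H^1$ with $\mathcal LZ=i\lambda Z$.

We may assume that $Z$ has a single horizontal frequency $k\ne0$. Then $Z$ is continuous, and $v\cdot\nabla=iV$, where $V=k\cdot v$ has finitely many zeros.

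Suppose that $\lambda=0$. The equation $iVr=r_3v'$ gives first $r_3=0$ and then $r=0$. By (2.18), $(\nabla\times b-b)\times v=\nabla\Pi$ for some $\Pi$ of frequency $k$. The scalar product with $v$ gives $V\Pi=0$, so $\Pi=0$. Thus $\nabla\times b-b=\theta v$ for some scalar $\theta\in L^2$. Taking the divergence gives $V\theta=0$, and so $\nabla\times b=b$. Since $|k|>1$, this forces $b=0$.

Suppose that $\lambda\ne0$, and let $\xi=r/(i\lambda)$. Then $b=iV\xi-\xi_3v'$, and hence $v\cdot\nabla b+b\cdot\nabla v=-V^2\xi$. The equation for $r$ becomes

$$S\xi=\nabla\Pi,\qquad S=V^2-(\lambda+mV)^2 .$$

Since $|m|<1$, the function $S(x_3)$ has finitely many zeros. The horizontal components of this equation show that $\Pi$ vanishes at each of them. Integrate between two consecutive zeros, or over a period if there are none. As $\nabla\cdot\xi=0$,

$$\int S|\xi|^2\,dx_3=\int\partial_3\big(\Pi\,\overline{\xi_3}\big)\,dx_3=0 .$$

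On such an interval $S$ has one sign, so $\xi=0$.

In both cases $Z=0$, a contradiction. $\square$

*Proof of Theorem 1.3.* Let $\kappa=\min(\nu,\mu)$, and put

$$X=[Z(0)]+\|e^{\kappa t/2}G\|_{2,2}.$$

Apply $1-\Delta_h$ to (2.17). Use the energy $\mathcal E$ for $Z_\ne$ and the usual energy for $\bar Z$. The term containing $A$ drops out, and the Poincaré inequality gives

$$\|e^{\kappa t/2}Z\|_{\infty,2}+\|e^{\kappa t/2}\nabla Z\|_{2,2}\lesssim X.\tag{2.19}$$

We claim that for every $\varepsilon>0$ there is $A_0$, independent of $T$ and of the solution, such that

$$\|Z_\ne\|_{2,2}\le\varepsilon X\qquad(A\ge A_0).\tag{2.20}$$

Take $\delta$ small and $T_1$ large, and let $J=[\delta,\min(T,T_1)-\delta]$. By (2.19), the times outside $J$ contribute at most $C(\delta+e^{-\kappa T_1})X^2$ to $\|Z_\ne\|_{2,2}^2$. Fix $\delta$ and $T_1$ so that this is at most $\varepsilon^2X^2/4$.

If $J$ is nonempty, choose a cutoff $\chi$ that equals $1$ on $J$, is supported in $(0,\min(T,T_1))$, and has $|\chi'|\lesssim\delta^{-1}$. Introduce the time $\tau=\int_0^te^{-\mu s}ds$, and let $U=\chi(1-\Delta_h)Z_\ne$. By (2.17) and (2.19),

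$$\|\nabla U\|_{L^2_\tau L^2}+\|(\partial_\tau-A\mathcal L)U\|_{L^2_\tau H^{-1}}\le C(\delta,T_1)X .$$

Take the Fourier transform in $\tau$ and apply Lemma 2.3 at each frequency. Returning to the time $t$, we get

$$\|U\|_{L^2_tL^2}\le C(\delta,T_1)\,(\eta+C_\eta A^{-1})X .$$

Choosing first $\eta$ small and then $A$ large proves (2.20).

Every term of $G$ contains a factor $Z_\ne$. Hence (2.1), (2.19) and (2.20) give

$$X\le CE+C\|e^{\kappa t/2}Z\|_{\infty,2}\|Z_\ne\|_{2,\infty}\le CE+C\varepsilon^{1/2}X^2 .$$

For $\varepsilon$ small in terms of $E$, continuity yields $X\le2CE$ throughout the interval of existence. By (2.19), $(u,h)$ is then bounded in $L^2_tL^\infty_x$. The inequality

$$\frac d{dt}\|\nabla(u,h)\|_{L^2}^2\lesssim\|(u,h)\|_{L^\infty}^2\|\nabla(u,h)\|_{L^2}^2$$

now bounds the $H^1$ norm, so the solution is global. $\square$

*Proof of Theorem 1.4.* We may take $\nu=\mu=1$. Put

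$$W=e^{t\Delta}\big(2Av_0(\cdot/R)\big),\qquad \zeta^+=u+h-W,\qquad \zeta^-=u-h.$$

Then $\zeta^\pm(0)=u_{01}\pm h_{01}$, and

$$\begin{aligned}\zeta^+_t-\Delta\zeta^++\mathbb P(\zeta^-\cdot\nabla\zeta^++\zeta^-\cdot\nabla W)&=0,\\ \zeta^-_t-\Delta\zeta^-+\mathbb P(\zeta^+\cdot\nabla\zeta^-+W\cdot\nabla\zeta^-)&=0.\end{aligned}\tag{2.21}$$

We use the Sobolev bound

$$\|a\otimes b\|_{H^1}\lesssim\|\nabla a\|_{H^1}\|b\|_{H^1}\qquad\text{on }\mathbb R^3.\tag{2.22}$$

First replace $W$ by the constant $W_*=2Av_0(0)$. The linear solutions are

$$\ell^+=e^{t\Delta}\zeta^+(0),\qquad \ell^-=\big(e^{t\Delta}\zeta^-(0)\big)(x-tW_*).$$

For each $t>0$, we have $\|\ell^+\otimes\ell^-\|_{H^1}\to0$ as $A\to\infty$. By (2.22) and dominated convergence, this also holds in $L^2(0,\infty)$. The constant transport term is skew in $H^1$, so the remainder $e=\zeta-\ell$ satisfies

$$\frac d{dt}\|e\|_{H^1}^2+\|\nabla e\|_{H^1}^2\lesssim\big(\|\nabla\ell\|_{H^1}^2+\|\nabla e\|_{H^1}^2\big)\|e\|_{H^1}^2+\|\ell^+\otimes\ell^-\|_{H^1}^2 .$$

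The integral $\int_0^\infty\|\nabla\ell\|_{H^1}^2\,dt$ is finite and independent of $A$. For large $A$, Gronwall's inequality and continuity therefore give a global solution $\zeta_*$, with $\zeta_*\in L^\infty H^1$ and $\nabla\zeta_*\in L^2H^1$. Fix such an $A$.

By (2.22), $\zeta_*^+\otimes\zeta_*^-\in L^2(0,\infty;L^2)$. Duhamel's formula, started at a large time, then shows that $\|\zeta_*^-(t)\|_{L^2}\to0$. Given $\varepsilon>0$, we can thus choose $T$ such that

$$\|\nabla\zeta_*(T)\|_{L^2}<1,\qquad\|\zeta_*^-(T)\|_{L^2}<\varepsilon.\tag{2.23}$$

Now return to the actual $W$. As $R\to\infty$, it stays bounded, it converges locally uniformly to $W_*$, and $\nabla W\to0$ uniformly. So $\zeta_*$ solves (2.21) up to the errors $\zeta_*^-\cdot\nabla W$ and $(W-W_*)\cdot\nabla\zeta_*^-$, which tend to zero in $L^2(0,T;L^2)$. Apply the $H^1$ energy estimate to $\zeta-\zeta_*$ on the fixed interval $[0,T]$. It shows that, for large $R$, the solution $\zeta$ exists on $[0,T]$ and also satisfies (2.23).

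After time $T$, the energy identity for $\zeta^-$ gives $\int_T^t\|\nabla\zeta^-\|_{L^2}^2\,ds\le\varepsilon^2$. Moreover $\|W\|_{L^\infty}+\|\nabla W\|_{L^3}\lesssim A$, uniformly in $R$. Set $y=\|\nabla\zeta\|_{L^2}^2$ and test (2.21) with $-\Delta\zeta^\pm$. The Sobolev and Young inequalities give

$$y'\lesssim(A^2+y^2)\,\|\nabla\zeta^-\|_{L^2}^2,$$

with a constant independent of $R$. If $\varepsilon^2(1+A^2)$ is small enough, then $y\le2$ for all $t\ge T$. Hence the solution is global and smooth. $\square$

## References

[1] L. Alpöge, T. Buckmaster, *Finite-time blow-up for the Navier–Stokes equations*, announcement (2026).

[2] A. Babin, A. Mahalov, B. Nicolaenko, *Global regularity of 3D rotating Navier–Stokes equations for resonant domains*, Indiana Univ. Math. J. 48 (1999).

[3] C. Bardos, C. Sulem, P.-L. Sulem, *Longtime dynamics of a conductive fluid in the presence of a strong magnetic field*, Trans. Amer. Math. Soc. 305 (1988).

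[4] J. Bedrossian, P. Germain, N. Masmoudi, *Dynamics near the subcritical transition of the 3D Couette flow I: below threshold case*, Mem. Amer. Math. Soc. 266 (2020).

[5] P. Constantin, C. Foias, *Navier–Stokes Equations*, University of Chicago Press, 1988.

[6] F. Bouchet, H. Morita, *Large time behavior and asymptotic stability of the 2D Euler and linearized Euler equations*, Physica D 239 (2010).

[7] P. Constantin, A. Kiselev, L. Ryzhik, A. Zlatoš, *Diffusion and mixing in fluid flow*, Ann. of Math. 168 (2008).

[8] M. Coti Zelati, A. Del Zotto, K. Widmayer, *Stability of viscous three-dimensional stratified Couette flow via dispersion and mixing*, preprint (2024).

[9] Y. Feng, B. Shi, W. Wang, *Dissipation enhancement of planar helical flows and applications to three-dimensional Kuramoto–Sivashinsky and Keller–Segel equations*, J. Differential Equations 313 (2022).

[10] F. Flandoli, D. Luo, *High mode transport noise improves vorticity blow-up control in 3D Navier–Stokes equations*, Probab. Theory Related Fields 180 (2021).

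[11] H. Fujita, T. Kato, *On the Navier–Stokes initial value problem I*, Arch. Ration. Mech. Anal. 16 (1964).

[12] C. He, X. Huang, Y. Wang, *On some new global existence results for 3D magnetohydrodynamic equations*, Nonlinearity 27 (2014).

[13] A. Kiselev, X. Xu, *Suppression of chemotactic explosion by mixing*, Arch. Ration. Mech. Anal. 222 (2016).

[14] H. Koch, D. Tataru, *Well-posedness for the Navier–Stokes equations*, Adv. Math. 157 (2001).

[15] Z. Lei, F. Lin, Y. Zhou, *Structure of helicity and global solutions of incompressible Navier–Stokes equation*, Arch. Ration. Mech. Anal. 218 (2015).

[16] T. Li, D. Wei, Z. Zhang, *Pseudospectral bound and transition threshold for the 3D Kolmogorov flow*, Comm. Pure Appl. Math. 73 (2020).

[17] Y. Lin, H. Zhang, Y. Zhou, *Global smooth solutions of MHD equations with large data*, J. Differential Equations 261 (2016).

[18] Z. Lin, M. Xu, *Metastability of Kolmogorov flows and inviscid damping of shear flows*, Arch. Ration. Mech. Anal. 231 (2019).

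[19] L. D. Meshalkin, Ya. G. Sinai, *Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid*, J. Appl. Math. Mech. 25 (1961).

[20] A. Majda, A. Bertozzi, *Vorticity and Incompressible Flow*, Cambridge University Press, 2002.

[21] OpenAI, *Finite time blowup for Navier–Stokes*, manuscript (2026).

[22] L. Pizzocchero, E. Tassi, *A global stability result for incompressible magnetohydrodynamics*, arXiv:2602.06933.

[23] M. Sermange, R. Temam, *Some mathematical questions related to the MHD equations*, Comm. Pure Appl. Math. 36 (1983).

[24] B. Shi, Y. Wang, preprint on the nonlinear stability of planar helical flow for the three-dimensional Navier–Stokes equations (2024).

[25] D. Wei, Z. Zhang, *Enhanced dissipation for the Kolmogorov flow via the hypocoercivity method*, Sci. China Math. 62 (2019).

[26] D. Wei, Z. Zhang, *Transition threshold for the 3D Couette flow in Sobolev space*, Comm. Pure Appl. Math. 74 (2021).

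[27] D. Wei, Z. Zhang, W. Zhao, *Linear inviscid damping and enhanced dissipation for the Kolmogorov flow*, Adv. Math. 362 (2020).

[28] L. Woltjer, *A theorem on force-free magnetic fields*, Proc. Natl. Acad. Sci. USA 44 (1958).
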